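\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[inline]{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremintro}{Theorem}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\KK}{\mathbb K}
\renewcommand{\P}{\mathbb P}
\newcommand{\kk}{\Bbbk}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\oX}{\overline X}
\newcommand{\dto}{\dashrightarrow}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
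\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Proj}{Proj}

\title{Zariski cancellation for del Pezzo surfaces of low degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We answer Zariski's birational cancellation question for general birationally superrigid del Pezzo surfaces $X$ of degree at most $3$ over a field of characteristic zero. For any surface $Y$, every birational map $X\times\P^1\dto Y\times\P^1$ lies over a birational map $X\dto Y$, which is an isomorphism if $Y$ is minimal. This applies to almost all del Pezzo surfaces of degree $1$ over $\Q$, and to every cubic surface of index $3$ with maximal Galois action. The proof determines all Mori fibre structures on $X\times\P^1$. We also prove cancellation for minimal conic bundles with $K^2\le -8$.
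\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Multiplying a variety by a projective space can destroy birational information. Whether a single extra variable is enough to do so is the \emph{birational cancellation problem}, raised by Zariski in 1949 (see~\cite{Segre}):
\begin{quote}
Suppose that $X\times\P^1$ and $Y\times\P^1$ are birational. Must $X$ and $Y$ be birational?
\end{quote}
In characteristic zero the answer is positive for curves, for varieties that are not uniruled, and for surfaces over an algebraically closed field. For these and related results see~\cite{Nagata,Deveney,Kang,BelovYu}. In general the answer is negative. Beauville, Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer~\cite{BCSS} found irrational surfaces $S$ over non-closed fields with $S\times\P^3$ rational, and Shepherd-Barron~\cite{SB} lowered $\P^3$ to $\P^2$. New stably rational quartic del Pezzo surfaces were recently found by Tschinkel and Zhang~\cite{TZ}.

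The first undecided case is thus that of geometrically rational surfaces over a non-closed field. The difficulty is that such surfaces have moduli. By the theorems of Segre and Manin~\cite{Manin,Isk}, birational del Pezzo surfaces of Picard rank $1$ and degree at most $3$ are isomorphic. To cancel $\P^1$ one therefore has to recover the surface itself from the function field of a ruled threefold. The Galois module $\Pic\oX$ and the invariants coming from quantum cohomology~\cite{KKPY} do not vary with the moduli. Pukhlikov's rigidity theorem for direct products~\cite{Pu05} does not allow a factor $\P^1$.

We solve the problem for the following class of surfaces.

\begin{definition}\label{def_general}
A del Pezzo surface $X$ of degree $d\le 3$ over a field $\kk$ of characteristic zero is \emph{general} if
\begin{enumerate}[label=(G\arabic*)]
\item\label{G1} the Galois group acts on $\Pic\oX$ through the full Weyl group $W(E_{9-d})$;
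\item\label{G2} the degree of every closed point of $X$ is divisible by $d$;
\item\label{G3} no point of degree at most $2$ is a singular point of a curve in $|-K_{\oX}|$.
\end{enumerate}
\end{definition}

Condition~\ref{G2} is empty for $d=1$, and it implies~\ref{G3} for $d=3$. Over $\Q$, almost all del Pezzo surfaces of degree $1$ are general, and so is a positive proportion of those of degree $2$ or $3$, see Example~\ref{example_Q}.

\begin{theoremintro}[Theorem~\ref{th_main}]\label{introA}
Let $X$ be a general del Pezzo surface of degree at most $3$, and let $Y$ be any surface over $\kk$. Then every birational map $X\times\P^1\dto Y\times\P^1$ lies over a birational map $X\dto Y$. If $Y$ is minimal, the latter map is an isomorphism.
\end{theoremintro}

In other words, $X\times\P^1$ has only one ruling, although it is geometrically rational. We deduce this from a description of all its Mori fibre structures.

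\begin{theoremintro}[Theorems~\ref{th_MFS} and~\ref{th_main}]\label{introB}
Let $X$ be as in Theorem~\ref{introA}. Up to birational automorphisms of $X\times\P^1$ over $X$, every Mori fibre structure on $X\times\P^1$ is birational to one of the two projections. Moreover,
$$\Bir(X\times\P^1)=\PGL_2(\kk(X))\rtimes\Aut(X).$$
\end{theoremintro}

The same framework gives an explicit range in which cancellation holds with no generality assumption.

\begin{theoremintro}[Theorem~\ref{th_conic}]\label{introC}
Let $X$ be a relatively minimal conic bundle over a curve of genus zero, over a field of characteristic zero, with $K_X^2\le -8$. If $X\times\P^1$ is birational to $Y\times\P^1$, then $X$ is birational to $Y$.
\end{theoremintro}

We do not settle the problem for all surfaces. Our results say nothing about those minimal geometrically rational surfaces with $K^2\ge -7$ that are not covered by Definition~\ref{def_general}.

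\medskip
Here is an outline of the proof of Theorem~\ref{introB}. We factor a birational map into Sarkisov links. Links over a curve or a surface are controlled by the birational superrigidity of $X$. The real task is to show that a link over a point can only start from the product $X\times\P^1$ itself. There are two kinds of candidates, and both come in unbounded families.

The first kind consists of the $\P^1$-bundles $\P(E)\to X$. We bound the discriminant of $E$ in terms of the second extremal ray of $\P(E)$. A large discriminant forces a rational anticanonical curve on $X$ with few Galois conjugates. A small discriminant produces a section of a twist of $E$, and this forces $E$ to be projectively trivial (Proposition~\ref{prop_P}).

The second kind consists of del Pezzo fibrations over $\P^1$ with constant generic fibre. Each fibre where such a fibration differs from the product determines a point of $\oX$. An intersection count shows that there are too few of these points to form an admissible Galois orbit (Proposition~\ref{prop_D}). The count follows Pukhlikov's method of supermaximal singularities~\cite{Pu98}, in the form given by Corti~\cite{Co00}, although the $K^2$-condition assumed there fails for a product. The use of inversion of adjunction to compare models of a del Pezzo fibration is taken from Park~\cite{Park}.

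Theorem~\ref{introC} combines Sarkisov's use of the divisor $4K+\Delta$~\cite{Sarkisov} with a Noether--Fano inequality on a ruled surface.

Section~\ref{section_prelim} contains the facts that we need on links, on linear systems and on general del Pezzo surfaces. Theorems~\ref{introA} and~\ref{introB} are proved in Section~\ref{section_main}. Section~\ref{section_conic} proves Theorem~\ref{introC} and depends only on Section~\ref{section_links}.

\subsection{Conventions}
The field $\kk$ has characteristic zero. Varieties are projective and geometrically integral, and maps are defined over $\kk$. Surfaces are smooth unless they occur as bases of Mori fibre spaces or are said to be singular. A bar denotes extension of scalars to $\bar\kk$. The degree of a point of $\oX$ is the number of its Galois conjugates. Intersection numbers are computed over $\bar\kk$, and $\equiv$ is numerical equivalence. Mori fibre spaces are terminal, and their $\Q$-factoriality and Picard ranks are taken over $\kk$. A linear system $\cH$ is \emph{mobile} if it has no fixed components. We write $H_1,H_2$ for two general members of $\cH$.

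\section{Preliminaries}\label{section_prelim}

\subsection{Sarkisov links}\label{section_links}

We use Corti's algorithm~\cite{Co95}. See~\cite[\S\S3--4]{BP} for an account over non-closed fields.

\begin{theorem}\label{th_links}
Every birational map between three-dimensional Mori fibre spaces is a composition of Sarkisov links. A link from $\pi\colon W\to B$ to $W'\to B'$ commutes with contractions $B\to T\leftarrow B'$, and the links can be chosen so that each satisfies one of the following conditions.
\begin{enumerate}[label=(\roman*)]
\item\label{link1} The morphism $B\to T$ is an isomorphism.
\item\label{link2} One has $\rho(B/T)=1$, and the link is the outcome of the two-ray game on $W$ over $T$. Moreover, there are a mobile system $\cH$ on $W$, a rational number $\mu>0$ and a $\Q$-divisor $A$ on $B$, ample over $T$, such that
\begin{equation}\label{eq_star}
(W,\tfrac1\mu\cH)\ \text{is terminal}\qquad\text{and}\qquad K_W+\tfrac1\mu\cH\equiv-\pi^*A.
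\end{equation}
\end{enumerate}
\end{theorem}

Case~\ref{link1} consists of the links of types I and II, and case~\ref{link2} of those of types III and IV. In the second case the algorithm gives a canonical pair. To make it terminal, replace $\frac1\mu\cH$ by $\frac{1-\eta}{\mu}\cH+\eta M$, where $M$ is a general ample $\Q$-divisor numerically equivalent to $-K_W$ over $B$ and $0<\eta\ll1$.

We will also use two standard facts about a Mori fibre space $\pi\colon W\to B$. First, the preimage of a prime divisor of $B$ is irreducible, and no divisor of $W$ is mapped to a subset of codimension at least $2$. Second, if $\dim W=3$ and $\dim B=2$, then $B$ has Du Val singularities~\cite[Th.~1.2.7]{MP}.

\subsection{Singularities of linear systems}

In this subsection the base field is algebraically closed.

\begin{lemma}\label{lemma_Corti}
Let $S$ be a smooth surface in a smooth threefold $V$, let $P\in S$, and let $\cH$ be a mobile system on $V$. Write $\mu^{-2}H_1\cdot H_2=Z^h+Z^v$, where $Z^v$ is the part supported in $S$. Suppose that $e>0$ and that some divisor with centre $P$ has discrepancy $0$ with respect to $(V,\frac1\mu\cH-eS)$. If $\mult_PZ^h\le4$, then
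$$\mult_PZ^v\ge 4-\mult_PZ^h+4e.$$
\end{lemma}
\begin{proof}
For $0\le\gamma<e$ the divisor has negative discrepancy with respect to $(V,\frac1\mu\cH-\gamma S)$. In this situation~\cite[Th.~3.12]{Co00} provides $\tau\in(0,1]$ with
$$\mult_PZ^h+\tau\mult_PZ^v\ge4(1+\gamma\tau).$$
Hence $\mult_PZ^v\ge(4-\mult_PZ^h)/\tau+4\gamma\ge 4-\mult_PZ^h+4\gamma$. Let $\gamma$ tend to $e$.
\end{proof}

\begin{lemma}\label{lemma_curve}
Let $W$ be a smooth threefold, let $g\colon W\to W_0$ be a birational morphism with fibres of dimension at most $1$, and let $\Gamma\cong\P^1$ be a contracted curve with $q=K_W\cdot\Gamma>0$. Let $\cH$ be a mobile system with $\mult_\Gamma\cH\le\mu$ and $\cH\cdot\Gamma<-q\mu$. Denote by $m$ the coefficient of $\Gamma$ in $\mu^{-2}H_1\cdot H_2$. Then $m>4/9$, and $m>q/2$ if $q\ge2$.
\end{lemma}
\begin{proof}
We may work over $\mathbb C$, above a small neighbourhood of the point $g(\Gamma)$. Put $c=(q+2)/(-\cH\cdot\Gamma)$, so that $c\mu<1+2/q$. Using discs transversal to the fibre, choose a line bundle $M$ of degree $-2$ on $\Gamma$ and of large degree on the other components of the fibre. Then $M-K_W-c\cH$ is $g$-nef. By relative Nadel vanishing~\cite[\S9.4]{Laz}, we have $R^1g_*(M\otimes\cJ)=0$, where $\cJ$ is the multiplier ideal of $c\cH$.

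Suppose that $\cJ$ is trivial at the generic point of $\Gamma$. Then $M\otimes\cJ\to M|_\Gamma$ has a cokernel of finite length. As $R^1g_*$ is right exact, this gives $H^1(\Gamma,M|_\Gamma)=0$, which is false. So the log canonical threshold of $\cH$ along $\Gamma$ is at most $c$.

An ideal of finite colength on a smooth surface germ, of order $e_1$ and multiplicity $e_2$, has log canonical threshold at least $1/e_1+e_1/e_2$, see~\cite[Th.~1.2]{DP}. Apply this to the base ideal of $\cH$ on a general surface transversal to $\Gamma$. With $x=\mult_\Gamma\cH/\mu\in(0,1]$ we get
$$\frac2{\sqrt m}\le\frac1x+\frac xm<1+\frac2q .$$
Thus $m>4/9$. If $q\ge2$, then $m>1$, so the middle term is a decreasing function of $x\in(0,1]$. It follows that $1+1/m<1+2/q$.
\end{proof}

\subsection{General del Pezzo surfaces}

Until the end of Section~\ref{section_main}, we fix a general del Pezzo surface $X$ of degree $d\le3$ and put $L=-K_X$.

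\begin{lemma}\label{lemma_X}
The following statements hold.
\begin{enumerate}
\item\label{X1} A class in $\Pic\oX$ with fewer than $27$ conjugates is an integer multiple of $L$. In particular, $\Pic X=\Z L$.
\item\label{X2} Let $G$ be the exceptional divisor of the blow-up of $X$ at a closed point of degree $d$. Then $L-G$ is nef.
\item\label{X3} Every birational map from $X$ to the total space of a two-dimensional Mori fibre space is an isomorphism. The same holds for $X_{\kk(t)}$ over $\kk(t)$.
\item\label{X4} Every birational map from $X$ to a del Pezzo surface with Du Val singularities is an isomorphism.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The stabiliser of a non-zero vector of $L^\perp\otimes\Q$ is a proper parabolic subgroup. Its index is at least $27$, $56$ or $240$ in $W(E_6)$, $W(E_7)$ or $W(E_8)$ respectively. The class $L$ is primitive.

(2) As $h^0(L)=d+1$, the point lies on a curve $C\in|L|$ defined over $\kk$. By (1), the curve $\overline C$ contains no $(-1)$-curve, so it is integral. If it were singular, its unique singular point would be rational, contrary to~\ref{G3}. So $C$ is smooth, and $L-G$ is the class of an irreducible curve of self-intersection $0$.

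(3) A Sarkisov link from a del Pezzo surface of Picard rank $1$ and degree $d$ starts with the blow-up of a closed point of degree less than $d$, see~\cite{Isk}. By~\ref{G2} there are no such points on $X$. By specialisation there are none on $X_{\kk(t)}$ either.

(4) Let $B'$ be the minimal resolution of the target. By (3), the minimal model program for $B'$ ends with $X$, so the induced map $B'\to X$ is a morphism. By~\ref{G2}, each blow-up lowers $K^2$ by at least $d$. Since $K_{B'}^2>0$, we get $B'=X$. This surface has no $(-2)$-curves.
\end{proof}

\begin{lemma}\label{lemma_nonlc}
Let $\Theta\equiv L$ be an effective $\Q$-divisor on $\oX$ such that $(\oX,\Theta)$ is not log canonical. Then it fails to be log canonical at exactly one point $P$, and $P$ is a singular point of an anticanonical curve. Moreover, one of the following holds:
\begin{enumerate}[label=(\alph*)]
\item\label{casea} $\mult_PC\le\frac2dL\cdot C$ for every curve $C\subset\oX$;
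\item\label{caseb} $d=3$, the point $P$ lies on exactly one line $\ell$, and $\mult_PC\le\frac12L\cdot C$ for every irreducible curve $C\ne\ell$.
\end{enumerate}
\end{lemma}
\begin{proof}
By~\cite[Th.~1.12]{CPW}, for every point $P$ where $(\oX,\Theta)$ is not log canonical there is a curve $C_P\in|L|$, contained in the support of $\Theta$, such that $(\oX,C_P)$ is not log canonical at $P$. Anticanonical curves are reduced, so $C_P$ is singular at $P$ and there are finitely many such points. The connectedness theorem~\cite[Th.~5.48]{KM}, or Nadel vanishing, applied to $(1-\eta)\Theta$ with $0<\eta\ll1$ shows that there is only one.

For $d\le2$ the system $|\frac2dL|$ defines a finite morphism, which gives~\ref{casea}. Let $d=3$. An irreducible curve $C\not\subset C_P$ satisfies $2\mult_PC\le C_P\cdot C=L\cdot C$. If $C_P$ is irreducible, this gives~\ref{casea}. Otherwise $C_P$ consists of a line and a smooth conic tangent at $P$, which gives~\ref{caseb}, or $P$ is an Eckardt point. In the last case all $45$ tritangent planes would give Eckardt points by~\ref{G1}, whereas a cubic surface in characteristic zero has at most $18$ of them~\cite[\S9.1]{Dolgachev}.
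\end{proof}

\begin{example}\label{example_Q}
Consider the following surfaces over $\Q$, ordered by the size of their integer coefficients:
\begin{enumerate}
\item $y^2=x^3+a_4(u,v)x+a_6(u,v)$, where $a_i$ is a form of degree $i$;
\item $w^2=f(x,y,z)$, where $f$ is a negative definite quartic form congruent to $x^4+3y^4+9z^4$ modulo $27$;
\item $f(x,y,z,w)=0$, where $f$ is a cubic form congruent to $x^3+2y^3+7z^3+14w^3$ modulo $49$.
\end{enumerate}
In each degree the generic surface has the full Weyl group as its Galois group, see~\cite{VAZ,Erne,Ekedahl}. By Hilbert's irreducibility theorem, \ref{G1} holds outside a set of density zero in each family.

In the first family $4a_4^3+27a_6^2$ is almost always irreducible, which gives~\ref{G3}. In the second family there are no real points, which gives~\ref{G2}. Comparing valuations, and using that $-1$ is not a square modulo $3$, we see that $f$ has no non-trivial zero over an extension of $\Q_3$ of degree at most $2$. This gives~\ref{G3}, because singular points of anticanonical curves lie on the curve $f=0$. In the third family $f$ has no non-trivial zero over an extension of $\Q_7$ of degree prime to $3$, since $2$ is not a cube modulo $7$. This gives~\ref{G2}. So almost all members of each family are general.
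\end{example}

\section{Main results}\label{section_main}

We first treat the two kinds of Mori fibre spaces from which a link over a point could start. Pull-backs of $L$ are again denoted by $L$.

\subsection{Ruled models}

\begin{prop}\label{prop_P}
Let $\pi\colon W\to X$ be a Mori fibre space with generic fibre $\P^1_{\kk(X)}$. Suppose that~\eqref{eq_star} holds with $A=\varepsilon L$, $\varepsilon>0$. Then $W\cong X\times\P^1$ over $X$.
\end{prop}
\begin{proof}
\emph{Step 1: $W$ is a projective bundle.}
Over the generic point of a curve in $X$, the scheme $W$ is regular and the fibre is an irreducible conic. A rational section meets this conic at a smooth rational point, so the conic is smooth. Thus $W$ is the projectivisation of a vector bundle away from finitely many points of $X$. This bundle extends to a vector bundle $E$ of rank $2$ on $X$. The varieties $W$ and $\P(E)=\Proj\Sym E$ are isomorphic in codimension $1$, and both have relatively ample anticanonical class. Hence $W\cong\P(E)$.

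Write $c_1(E)=cL$ and put $D=4c_2(E)-c^2d$. This number does not change when $E$ is twisted. By~\ref{G2}, the number $c_2(E)$ is divisible by $d$. Therefore
\begin{equation}\label{eq_parity}
D\in4d\Z\ \text{ if $c$ is even},\qquad D\in3d+4d\Z\ \text{ if $c$ is odd}.
\end{equation}
Let $\xi$ be the tautological class and $N=-K_W=2\xi+(1-c)L$. Then
$$N^3=6d-2D,\qquad N^2\cdot L=4d,\qquad N\cdot L^2=2d.$$
The cycle $Z=\mu^{-2}H_1\cdot H_2$ is effective and has class $(N-\varepsilon L)^2$. In particular,
\begin{equation}\label{eq_LZ}
0\le L\cdot Z=4d(1-\varepsilon)<4d.
\end{equation}

\emph{Step 2: either $D\le3d$, or $d=1$ and $D=4$.}
Suppose not. By~\eqref{eq_parity}, either $D\ge7d$, or $d\ge2$ and $D=4d$. Let $s\ge0$ be the least number such that $N+sL$ is nef. Since $0<\varepsilon\le1$, we have
$$0\le(N+sL)\cdot Z=N^3-8d\varepsilon+2d\varepsilon^2+4ds(1-\varepsilon)<N^3+4ds.$$
Hence
\begin{equation}\label{eq_s}
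s>\frac{D-3d}{2d}>0.
\end{equation}

The class $N+sL$ vanishes on the extremal ray of $W$ that is not contracted by $\pi$. This ray is negative for $K_W+\frac1\mu\cH\equiv-\varepsilon L$. So it has a contraction $g$, and $R^1g_*\cO_W=0$. The ray is also negative for the mobile system $\cH$, so $g$ contracts only finitely many curves. Let $\Gamma\subset\overline W$ be one of them. Then $\Gamma\cong\P^1$ and
$$q:=K_W\cdot\Gamma=sL\cdot\Gamma>0.$$
Lemma~\ref{lemma_curve} applies to $\Gamma$, because a terminal pair satisfies $\mult_\Gamma\cH\le\mu$.

Let $m$ be the coefficient of $\Gamma$ in $Z$ and let $\nu$ be the number of conjugates of $\Gamma$. By~\eqref{eq_LZ} we have $\nu m\,L\cdot\Gamma<4d$. As $m>4/9$, this gives $\nu<9d\le27$. By Lemma~\ref{lemma_X}(\ref{X1}), the class of $\pi_*\Gamma$ is $aL$ for an integer $a\ge1$. Thus
$$q=sad\qquad\text{and}\qquad\nu ma<4.$$

Assume that $D\ge7d$. Then $s>2$ by~\eqref{eq_s}, so $q\ge2a+1$ and $m>a+\frac12$. Hence $a=1$ and $\nu\le2$.

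Assume that $d\ge2$ and $D=4d$. Then $s>\frac12$ and $c$ is even, so $q>ad/2$ and $q$ has the same parity as $ad$. If $a\ge2$, then $q\ge4$ and $m>2$, which is impossible. So $a=1$ and $q\ge d$, whence $m>d/2$. This gives $\nu\le3$ for $d=2$ and $\nu\le2$ for $d=3$.

In both cases $\pi(\Gamma)$ is an integral anticanonical curve with rational normalisation. Its unique singular point has degree at most $\nu$, hence at most $2$ by~\ref{G2}. This contradicts~\ref{G3}.

\emph{Step 3: $E$ is projectively trivial.}
Twist $E$ so that $H^0(E)\ne0$ and $H^0(E(-L))=0$. Since $\Pic X=\Z L$, a non-zero section of $E$ vanishes on a finite subscheme $\Sigma$, and we get an exact sequence
$$0\to\cO_X\to E\to I_\Sigma(cL)\to0.$$
The section defines a prime divisor on $W$, which is not contained in $H_1$. So the equation of $H_1$ maps to a non-zero element of
\begin{equation}\label{eq_section}
H^0\bigl(X,I_\Sigma^{2\mu}\otimes\cO_X(\mu(c+1-\varepsilon)L)\bigr).
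\end{equation}
In particular $c+1-\varepsilon\ge0$, that is, $c\ge0$.

Suppose that $c\ge2$. Let $E_0$ be the twist of $E$ with $c_1(E_0)=c_0L$, where $c_0\in\{0,1\}$. Then $H^0(E_0)=0$, and $H^2(E_0)$ is dual to $H^0(E_0(-(c_0+1)L))=0$. Thus $\chi(E_0)\le0$. On the other hand, Riemann--Roch gives
$$\chi(E_0)=2-\frac D4\ \text{ if }c_0=0,\qquad\chi(E_0)=2+\frac{3d-D}4\ \text{ if }c_0=1.$$
By Step 2 and~\eqref{eq_parity} this is positive, a contradiction. So $c\in\{0,1\}$.

By Step 2 and~\eqref{eq_parity} again, $\Sigma$ has length $(D+c^2d)/4\le d$. If it is non-empty, it is a reduced closed point of degree $d$ by~\ref{G2}. Then~\eqref{eq_section} shows that $(c+1-\varepsilon)L-2G$ is $\Q$-effective on the blow-up of $\Sigma$. Its intersection with $L-G$ equals $d(c-1-\varepsilon)<0$, contrary to Lemma~\ref{lemma_X}(\ref{X2}).

Hence $\Sigma=\varnothing$. As $H^1(X,\cO_X(-cL))=0$, we get $E\cong\cO_X\oplus\cO_X(cL)$. Finally, $H^0(E(-L))=0$ forces $c=0$.
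\end{proof}

\subsection{Del Pezzo fibrations}

Put $V=X\times\P^1$. We write $F$ for the class of a geometric fibre over $\P^1$, and $X_t\subset\overline V$ for the fibre over $t\in\P^1(\bar\kk)$.

\begin{prop}\label{prop_D}
Let $\pi\colon W\to\P^1$ be a Mori fibre space, and let $\varphi\colon V\dto W$ be a birational map over $\P^1$. Suppose that~\eqref{eq_star} holds with $\deg A=\varepsilon>0$. Then $\varphi$ is an isomorphism.
\end{prop}
\begin{proof}
\emph{Step 1: bad fibres.}
By Lemma~\ref{lemma_X}(\ref{X3}), the map $\varphi$ is an isomorphism on generic fibres. So the strict transform $\cH_V$ of $\cH$ has class $\mu(L+bF)$ for some $b\in\Q$. On a common resolution, the pull-backs of $K_V+\frac1\mu\cH_V$ and $K_W+\frac1\mu\cH$ differ by a vertical divisor that is numerically trivial over $\P^1$. Such a divisor is a combination of fibres. Hence there are $e_t\in\Q$, almost all zero, such that
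\begin{equation}\label{eq_crepant}
\Bigl(\overline V,\tfrac1\mu\cH_V-\sum_te_tX_t\Bigr)\ \text{ and }\ \bigl(\overline W,\tfrac1\mu\cH\bigr)\ \text{ have the same discrepancies.}
\end{equation}
Comparing numerical classes, we get
\begin{equation}\label{eq_b}
b=2-\varepsilon+\sum_te_t.
\end{equation}

The number $e_t$ is the discrepancy of $X_t$. Since $(W,\frac1\mu\cH)$ is terminal, we have $e_t\ge0$, with equality exactly when $\varphi$ does not contract $X_t$. Call $t$ \emph{bad} if $e_t>0$. The fibres of $\pi$ over closed points are irreducible. So if there are no bad points, $\varphi$ is an isomorphism in codimension $1$. It is then an isomorphism, because $-K_V$ and $-K_W$ are ample over $\P^1$. From now on we assume that bad points exist, and derive a contradiction.

Let $t$ be bad, and let $G$ be a component of the fibre of $\overline W$ over $t$. By~\eqref{eq_crepant}, the divisor $G$ has discrepancy $0$ with respect to $(\overline V,\frac1\mu\cH_V-e_tX_t)$. So its discrepancy with respect to $(\overline V,\frac1\mu\cH_V+X_t)$ is less than $-1$. Let $H_1,H_2\in\cH_V$ be general. By inversion of adjunction~\cite[Th.~5.50]{KM}, the pair $(X_t,\frac1\mu H_1|_{X_t})$ is not log canonical along the centre of $G$. By Lemma~\ref{lemma_nonlc}, this centre is a point $(P_t,t)$, and it does not depend on $G$. In particular, the map $t\mapsto P_t\in\oX$ is Galois equivariant.

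\emph{Step 2: counting.}
Write $\mu^{-2}H_1\cdot H_2=Z^h+\sum_tZ_t$, where $Z_t$ is supported in $X_t$ and all components of $Z^h$ dominate $\P^1$. For bad $t$ put
$$m_t=\mult_{(P_t,t)}Z^h,\qquad\delta_t=L\cdot Z_t-2de_t.$$
Then $m_t\le Z^h\cdot F=d$. Since $L\cdot(L+bF)^2=2bd$, formula~\eqref{eq_b} gives
\begin{equation}\label{eq_budget}
L\cdot Z^h+\sum_{t\text{ bad}}\delta_t<4d.
\end{equation}
By Lemma~\ref{lemma_Corti},
\begin{equation}\label{eq_local}
\mult_{P_t}Z_t\ge4-m_t+4e_t.
\end{equation}
If $P_t$ satisfies Lemma~\ref{lemma_nonlc}\ref{casea}, it follows that
\begin{equation}\label{eq_delta}
\delta_t\ge\frac d2(4-m_t)\ge\frac{d(4-d)}2.
\end{equation}
For $d\le2$ this applies to all bad points, so by~\eqref{eq_budget} there are at most $d+1$ of them. Then $P_t$ has degree at most $d+1$, hence at most $2$ by~\ref{G2}. This contradicts~\ref{G3}. It remains to treat $d=3$.

\emph{Step 3: points on lines.}
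Suppose that $P_t$ satisfies Lemma~\ref{lemma_nonlc}\ref{caseb}. Write $Z_t=\lambda\ell+R$, where $\ell$ is not a component of $R$. Then~\eqref{eq_local} gives
$$\lambda+\tfrac12L\cdot R\ge1+4e_t.$$
Contract $\ell$ to a point $p$ of a quartic del Pezzo surface $X'$, and let $\sigma\colon\overline V\to X'\times\P^1$ be the induced morphism. The class $K_V+\frac1\mu\cH_V-e_tX_t$ is a multiple of $F$, so $\sigma$ is crepant for this pair. The horizontal part of $\mu^{-2}\sigma_*H_1\cdot\sigma_*H_2$ has degree $K_{X'}^2=4$ over $\P^1$. Its part in the fibre over $t$ is $\sigma_*R$. So Lemma~\ref{lemma_Corti} applies at $(p,t)$ and yields
$$\ell\cdot R=\mult_p\sigma_*R\ge4e_t.$$
As $L-\ell$ is nef, we get $L\cdot R\ge4e_t$. Therefore $L\cdot Z_t=\lambda+L\cdot R\ge1+6e_t$, that is, $\delta_t\ge1$.

Together with~\eqref{eq_delta} and~\eqref{eq_budget}, this shows that there are at most $11$ bad points. But a point lying on exactly one line has at least $27$ conjugates. So case~\ref{caseb} does not occur, and~\eqref{eq_delta} holds for all bad $t$. In particular there are at most $7$ bad points.

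\emph{Step 4: the horizontal part.}
Let $O$ be a Galois orbit of points of the form $P_t$. By Step 3 and~\ref{G2}, it has $3$ or $6$ elements. For each $P\in O$ choose a bad point $t(P)$ with $P_{t(P)}=P$. Write
$$Z^h=Z'+\sum_{P\in O}\kappa_P\,(\{P\}\times\P^1),$$
where $Z'$ contains none of these constant sections. Put $\kappa=\sum\kappa_P$ and $m'_P=\mult_{(P,t(P))}Z'$. Then
$$m_{t(P)}=\kappa_P+m'_P,\qquad m'_P\le Z'\cdot F=3-\kappa.$$
Moreover, the push-forward of $Z'$ to $\oX$ has multiplicity at least $m'_P$ at $P$.

If $|O|=3$, then $L\cdot Z'\ge\sum m'_P$ by Lemma~\ref{lemma_X}(\ref{X2}). By~\eqref{eq_delta}, the left side of~\eqref{eq_budget} is at least
$$\sum m'_P+\frac32\Bigl(12-\kappa-\sum m'_P\Bigr)\ge18-\frac32\kappa-\frac32(3-\kappa)=\frac{27}2.$$
If $|O|=6$, choose $P$ with $\kappa_P$ minimal, so that $m'_P\le3-6\kappa_P$. Since $L$ is very ample, $L\cdot Z'\ge m'_P$. The left side of~\eqref{eq_budget} is then at least
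$$m'_P+\frac32(4-\kappa_P-m'_P)+5\cdot\frac32\ge12+\frac32\kappa_P\ge12.$$
Both estimates contradict~\eqref{eq_budget}.
\end{proof}

\subsection{Mori fibre structures and cancellation}

Put $\KK=\kk(X\times\P^1)$.

\begin{theorem}\label{th_MFS}
Let $W\to B$ be a Mori fibre space with an identification $\kk(W)=\KK$. Then the subfield $\kk(B)\subset\KK$ is of one of the following types:
\begin{enumerate}
\item[\textup{(P)}] $\kk(B)=\kk(X)$;
\item[\textup{(D)}] $\kk(B)=\kk(t)$ for some $t$ with $\KK=\kk(X)(t)$.
\end{enumerate}
\end{theorem}
\begin{proof}
The projection $X\times\P^1\to X$ is of type (P). By Theorem~\ref{th_links}, it suffices to check that a link over $T$ from a space $W\to B$ of one of the two types leads to a space $W'\to B'$ of one of the two types.

Let $W\to B$ be of type (P). If $\dim T=2$, then $\kk(B')=\kk(T)=\kk(B)$. Otherwise we are in case~\ref{link2}.

Suppose that $\dim T=1$. By~\eqref{eq_star}, the generic fibre of $W\to T$ is a smooth surface with nef and big anticanonical class, so it is geometrically rational. Hence the generic fibre of $B\to T$ has genus zero. Then $X$ is birational to a conic bundle, contrary to Lemma~\ref{lemma_X}(\ref{X3}).

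Suppose that $\dim T=0$. Then $B$ is a geometrically rational surface of Picard rank $1$ with Du Val singularities, so $-K_B$ is ample. By Lemma~\ref{lemma_X}(\ref{X4}) we have $B=X$, and by Proposition~\ref{prop_P} we have $W\cong X\times\P^1$ over $X$. The two-ray game on this product gives its second projection, which is of type (D).

Now let $W\to B$ be of type (D). If $T=B$, then the generic fibre of $W'\to B'$ over $T$ is a two-dimensional Mori fibre space birational to $X_{\kk(t)}$. By Lemma~\ref{lemma_X}(\ref{X3}) its base is a point, so $\kk(B')=\kk(t)$. If $T$ is a point, then $W=X\times\P^1$ by Proposition~\ref{prop_D}. The two-ray game gives the projection to $X$, which is of type (P).
\end{proof}

\begin{theorem}\label{th_main}
Let $Y$ be a surface over $\kk$. Every birational map $X\times\P^1\dto Y\times\P^1$ lies over a birational map $X\dto Y$, which is an isomorphism if $Y$ is minimal. Moreover, $\Bir(X\times\P^1)=\PGL_2(\kk(X))\rtimes\Aut(X)$.
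\end{theorem}
\begin{proof}
The given map identifies $\kk(Y\times\P^1)$ with $\KK$. Theorem~\ref{th_MFS}, applied to $Y\times\P^1\to Y$, shows that $\kk(Y)=\kk(X)$ as subfields of $\KK$. A minimal geometrically rational surface is the total space of a Mori fibre space, so the second claim follows from Lemma~\ref{lemma_X}(\ref{X3}). Taking $Y=X$, we obtain a homomorphism $\Bir(X\times\P^1)\to\Aut(X)$. It is left inverse to the natural inclusion, and its kernel is $\Aut(\KK/\kk(X))=\PGL_2(\kk(X))$.
\end{proof}

\section{Conic bundles with many degenerate fibres}\label{section_conic}

In this section $X\to C$ is a relatively minimal conic bundle over a smooth curve of genus zero. Let $Q$ be its generic fibre, and let $\Lambda\subset C$ be the set of closed points with singular fibre. The total degree of $\Lambda$ is $n=8-K_X^2$. As before, $\KK=\kk(X\times\P^1)$. We will use Witt's theorem: the kernel of the map from the Brauer group of a field to that of the function field of a conic is generated by the class of the conic, and this class determines the conic.

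\begin{theorem}\label{th_conic}
Suppose that $n\ge16$. If $Y$ is a surface and $Y\times\P^1$ is birational to $X\times\P^1$, then $Y$ is birational to $X$.
\end{theorem}
\begin{proof}
We claim that $\kk(C)\subset\kk(B)$ for every Mori fibre space $W\to B$ with function field $\KK$. This holds for $X\times\P^1\to X$. So it suffices to consider a link over $T$ from a space $\pi\colon W\to B$ with $\kk(C)\subset\kk(B)$, and to prove that $\kk(C)\subset\kk(T)$.

By Lemma~\ref{lemma_nodP} below, $B$ is a surface. We may assume that $\dim T\le1$, so that~\eqref{eq_star} holds. Let $M$ be the class of a geometric fibre of $B\to T$ if $\dim T=1$, and let $M=-K_B$ if $\dim T=0$. In the second case $B$ is a del Pezzo surface with Du Val singularities. In both cases $M$ is nef and $A\cdot M>0$.

Let $\Delta\subset B$ be the discriminant curve of $\pi$. One has $\pi_*(K_W^2)\equiv-4K_B-\Delta$, see~\cite[\S3]{Prokhorov}. Therefore the effective cycle $\mu^{-2}\pi_*(H_1\cdot H_2)$ has class $-4K_B-\Delta-4A$. It follows that $(4K_B+\Delta)\cdot M<0$. Let $e$ be the degree of $M$ on a general geometric fibre of $B\dto C$. By Lemma~\ref{lemma_NF} below,
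$$\text{either}\quad e=0\quad\text{or}\quad8e^2\le(n-8)e^2<4M^2.$$
If $\dim T=1$, then $M^2=0$. So $e=0$, which means that $\kk(C)\subset\kk(T)$. If $\dim T=0$, then $e\ge2$, because $B$ has canonical singularities and the fibres are rational curves. Hence $M^2>8$ and $\overline B\cong\P^2$. But then $e\ge3$ and $M^2=9$, a contradiction. The claim is proved.

Applying the claim to $Y\times\P^1\to Y$, we get $\kk(C)\subset\kk(Y)\subset\KK$. By L\"uroth's theorem, $\kk(Y)$ is the function field of a conic $Q'$ over $\kk(C)$. The field $\KK$ is purely transcendental over the function fields of both $Q$ and $Q'$. By Witt's theorem $Q\cong Q'$, so $X$ and $Y$ are birational.
\end{proof}

It remains to prove the two lemmas. In both of them we assume that $n>0$, so that $Q$ has no rational point.

\begin{lemma}\label{lemma_nodP}
There is no Mori fibre space $W\to B$ with function field $\KK$ such that $\dim B=1$ and $\kk(C)\subset\kk(B)$.
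\end{lemma}
\begin{proof}
Put $F=\kk(C)$. This field is algebraically closed in $\KK$, so we would have $\kk(B)=F$. The generic fibre $S$ would be a del Pezzo surface of Picard rank $1$ over $F$, birational to $Q\times\P^1$. Then
$$(\Pic\overline S)^{\Gal(\overline F/F)}/\Pic S\cong\ker(\Br F\to\Br F(S))\cong\Z/2\Z.$$
So $K_S$ is divisible by $2$ in $\Pic\overline S$, and $\overline S\cong\P^1\times\P^1$. Thus $S$ is the Weil restriction of a conic $Q_1$ over a quadratic extension $F'/F$. The conic $Q_1$ splits over $F'(S)$, so by Witt's theorem it is isomorphic to $Q_{F'}$ or to $\P^1_{F'}$. In either case it descends to $F$, and the diagonal is a curve of bidegree $(1,1)$ on $S$. The quotient above is then trivial, a contradiction.
\end{proof}

\begin{lemma}\label{lemma_NF}
Let $W\to B$ be a Mori fibre space with function field $\KK$ such that $\dim B=2$ and $\kk(C)\subset\kk(B)$, and let $\Delta$ be its discriminant curve. Let $M$ be a nef $\Q$-divisor on $B$ of degree $e>0$ on a general geometric fibre of $B\dto C$. Then
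$$(4K_B+\Delta)\cdot M\ge(n-8)e-\frac{4M^2}e.$$
\end{lemma}
\begin{proof}
Choose a resolution $\widetilde B\to B$ on which the map to $C$ is a morphism, and pull $M$ back to it. The generic fibre of $\widetilde B\to C$ has genus zero. Let $f$ be the class of a geometric fibre, so that $(K_{\widetilde B}+\frac2eM)\cdot f=0$.

Run the $(K_{\widetilde B}+\frac2eM)$-minimal model program over $C$. Since $M$ is nef, each step contracts an orbit of $(-1)$-curves. At the end the divisor is trivial on all fibre components, and we continue to contract $(-1)$-curves in fibres. We obtain a morphism $\sigma\colon\widetilde B\to S$ to a relatively minimal conic bundle over $C$, with
$$\sigma_*M\equiv-\tfrac e2K_S+bf,\qquad K_{\widetilde B}+\tfrac2eM\equiv\tfrac{2b}ef+(\text{effective divisor})$$
for some $b\in\Q$. Intersecting the second relation with $M$ gives
\begin{equation}\label{eq_2b}
2b\le K_B\cdot M+\frac{2M^2}e.
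\end{equation}

Let $r=8-K_S^2$ be the number of singular geometric fibres of $S$. Let $\Phi\subset S$ be the union of the smooth fibres over points of $\Lambda$, and let $\widetilde\Phi\subset\widetilde B$ be its strict transform. Then $\Phi$ consists of at least $n-r$ geometric fibres.

We claim that every component of $\widetilde\Phi$ that is not contracted on $B$ maps into $\Delta$. Near $\lambda\in\Lambda$ the conic $Q$ has an equation $x^2-ay^2=uz^2$, where $u$ is a uniformiser and $a$ is a unit whose residue is not a square. A component over $\lambda$ violating the claim would give a divisor on $W$ along which $u$ has order $1$. The function field of this divisor would be obtained from $\kk(\lambda)$ by passing twice to the function field of a smooth conic, so $a$ would remain a non-square there. Comparing the parities of valuations, we would get $Q(\KK)=\varnothing$, which is absurd.

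Thus $\Delta\cdot M\ge\widetilde\Phi\cdot M$. Since the pair $(S,\frac12\Phi)$ is canonical, we obtain
\begin{align*}
(K_B+\tfrac12\Delta)\cdot M&\ge(K_{\widetilde B}+\tfrac12\widetilde\Phi)\cdot M\ge(K_S+\tfrac12\Phi)\cdot\sigma_*M\\
&\ge-\tfrac e2(8-r)-2b+\tfrac e2(n-r)=\tfrac e2(n-8)-2b.
\end{align*}
It remains to multiply by $2$ and apply~\eqref{eq_2b}.
\end{proof}

\end{document}
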